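\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\epsilon}
\newcommand{\bs}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Complete bounded minimal submanifolds]{Complete bounded minimal submanifolds \\ of every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complete bounded immersed minimal hypersurfaces in $\R^{n+1}$ for all $n\ge3$. Calabi's conjecture, which Nadirashvili disproved for surfaces, therefore fails in every dimension. More generally, every immersion of a closed manifold of dimension at least two into a Riemannian manifold of larger dimension is a uniform limit of continuous maps that are complete minimal immersions off a Cantor set (Theorem \ref{Main}). The method also gives complete properly immersed minimal hypersurfaces in all convex domains of $\R^{n+1}$ and in all relatively compact, strictly mean convex Riemannian domains (Section \ref{proper}).
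\end{abstract}
\maketitle

\section{Introduction}
A classical problem in the theory of minimal submanifolds is whether completeness forces them to spread out in the ambient space. In 1965 Calabi \cite{Calabi} conjectured that a complete minimal hypersurface in a Euclidean space is unbounded. Following work of Jorge and Xavier \cite{JX}, Nadirashvili \cite{Nad} found an immersed counterexample in $\R^3$. There is now an extensive theory of such surfaces; see \cite{ADFL1,ADFL2,AF,FMM,MM}.

That theory rests on the Weierstrass representation, which is not available for hypersurfaces of higher dimension. Products of Nadirashvili's surfaces, and the complete bounded complex submanifolds of Jones \cite{Jones} and Globevnik \cite{Glob}, have even dimension and codimension at least two. To our knowledge, Calabi's conjecture has remained open in $\R^{n+1}$ for every $n\ge3$; see \cite{ABD} for related positive results. In curved ambient spaces, even surfaces have been obtained only with the help of special structure, such as twistor spaces \cite{F1}. Here we treat all dimensions, codimensions and metrics.

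Manifolds, metrics and immersions are assumed smooth. We denote the mean curvature vector of an immersion $f$ by $H_f$, so $f$ is {\em minimal} if $H_f=0$. It is {\em complete} if the induced metric is complete. The boundary of a set $W$ is written $bW$.

\begin{theorem}\label{Main}
Let $X$ be a Riemannian manifold of dimension $m$, and let $M$ be a closed connected manifold of dimension $n$, where $2\le n<m$. Let $f_0\colon M\to X$ be an immersion and $W\subset M$ a nonempty open set containing $\supp H_{f_0}$ (for instance, $W=M$). Then $f_0$ can be approximated, uniformly on $M$ and in any $C^k$ norm on $M\bs W$, by continuous maps $f\colon M\to X$ for which there is a Cantor set $Z\subset W$ such that
\begin{itemize}
\item[(i)] $f\colon M\bs Z\to X$ is a complete minimal immersion, and
\item[(ii)] $M\bs Z$ is connected, and $\pi_1(M\bs Z)=\pi_1(M)$ if $n\ge3$.
\end{itemize}
If $m>2n$, then $f$ can be chosen injective on $M\bs Z$.
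\end{theorem}

Take $M=S^n$, and pass to the universal covering of $M\bs Z$ when $n=2$. This gives the following.

\begin{corollary}\label{Calabi}
(a) For every $n\ge2$ there is a complete, simply connected, immersed minimal hypersurface in $\R^{n+1}$ with bounded image.

(b) Every nonempty open set in a Riemannian manifold of dimension $m\ge3$ contains complete, simply connected, immersed minimal submanifolds of each dimension $2,\ldots,m-1$. In particular, it contains a complete minimal disc.
\end{corollary}

The earlier result closest to Theorem \ref{Main} is Forstneri\v c's construction \cite{F2} of complete bounded minimal surfaces in $\R^3$ with a Cantor set of ends.

Our second theorem is a Riemannian counterpart of the theorem of Drinovec Drnov\v sek and Forstneri\v c \cite[Theorem 1.1]{DF} on proper holomorphic maps, in the case without critical points. The trace of the Hessian takes the place of the Levi form.

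\begin{theorem}\label{Main2}
Let $X$, $M$, $f_0$ and $W$ be as in Theorem \ref{Main}, and let $\Omega\subset X$ be an open set containing $f_0(\overline W)$. Let $\rho\colon\Omega\to(0,\infty)$ be a smooth function without critical points such that $\{c_1\le\rho\le c_2\}$ is compact whenever $0<c_1<c_2$, and
\begin{equation}\label{convex}
\tr_\Pi\Hess\rho>0\quad\text{for every $n$-plane }\Pi\subset\ker d\rho .
\end{equation}
Then there are a Cantor set $Z\subset W$ satisfying (ii) and a complete minimal immersion $f\colon M\bs Z\to X$, as close to $f_0$ on $M\bs W$ as we wish, such that $f(W\bs Z)\subset\Omega$ and
\[
\lim_{z\to Z}\rho(f(z))=+\infty .
\]
If $m>2n$, then $f$ can be chosen injective.
\end{theorem}

A smooth boundary is {\em strictly $n$-convex} if the sum of any $n$ of its principal curvatures with respect to the inner normal is positive. For $m=n+1$ this is strict mean convexity.

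\begin{corollary}\label{domains}
Let $2\le n<m$. Let $D$ be a convex domain in $\R^m$, or a relatively compact domain with nonempty, smooth, strictly $n$-convex boundary in a Riemannian $m$-manifold. Then there are a Cantor set $Z\subset S^n$ and a complete proper minimal immersion $S^n\bs Z\to D$. If $m>2n$, there is such an embedding.
\end{corollary}

For surfaces in Euclidean domains, results of this kind are due to Mart\'\i n and Morales \cite{MM} and to Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{ADFL1,ADFL2}.

The scheme of the proofs comes from \cite{DF}. There the boundary of a subvariety is moved by many localized corrections tangent to the level sets of a function, so that the function changes only to second order, and the corrections are glued to the given map. Our version has three ingredients.

The first is a supply of local corrections, which replace the peak functions of \cite{DF}. They are thin spheres of radius about $\e$ that are minimal except along two rims. Such a sphere lies along a level set, and yet it has an arbitrarily prescribed tangent plane at a point near its center (Lemma \ref{model}).

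The second replaces the gluing of sprays. We concentrate the mean curvature of an arbitrary immersion into many point charges, and turn each charge into a small catenoidal neck leading to one of the spheres. All the mean curvature is thereby moved to the rims (Proposition \ref{gluing}). Replacing poles by catenoids is a familiar device; see Fakhi and Pacard \cite{FP} and Kapouleas \cite{Kap}. Here the initial submanifold is far from minimal, and no balancing condition arises because each neck has its own sphere, which is free to tilt.

The third is Nadirashvili's use of Pythagoras' theorem \cite{Nad}: $N$ tangential steps of size $1/N$ add a definite amount of length, but change the squared distance from a point by only $O(1/N)$.

\begin{example}
{\em The strict inequality in (\ref{convex}) cannot be replaced by a weak one.} Let $X$ be the product of a flat torus with $\R$, and let $\rho$ be the last coordinate on $\Omega=\{\rho>0\}$. The last coordinate is harmonic on every minimal submanifold. By the minimum principle it cannot tend to $+\infty$ at infinity.
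\end{example}

Our hypersurfaces have infinitely many ends, we do not remove their self-intersections, and for $n=2$ we do not control the conformal structure. In particular, we do not answer the following.

\begin{question}
For $n\ge3$, can a complete bounded minimal hypersurface in $\R^{n+1}$ be embedded? Can it be diffeomorphic to $\R^n$?
\end{question}

{\em Organization of the paper.} Sections \ref{graphs} and \ref{catenoids} contain the estimates for normal graphs and catenoids. The spheres are built in \S\ref{spheres} and attached in \S\ref{necks}. We prove Theorem \ref{Main} in \S\ref{proof}, and Theorem \ref{Main2} and Corollary \ref{domains} in \S\ref{proper}.

\section{Normal graphs and the Jacobi operator}\label{graphs}
Let $F\colon\Sigma\to X$ be an immersion. For a small normal section $v$ put $F_v=\exp_F v$. Transport $H_{F_v}$ back along the geodesics $\exp_F(tv)$, project it to the normal bundle of $F$, and call the result $\cH_F(v)$. This is a quasilinear elliptic expression in $v$ which vanishes exactly where $F_v$ is minimal. Write
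\[
\cH_F(v)=H_F+L_Fv+Q_F(v),
\]
where $L_F$ is the linearization at $0$. It is the {\em Jacobi operator}, the sum of the normal Laplacian and a symmetric bundle endomorphism. Normal bundles of nearby immersions will always be identified by transport and projection.

A {\em patch of size $\ell$} is a piece of $F$ which, after distances in $X$ are divided by $\ell$, is a graph over a ball of fixed radius in a coordinate chart. We require fixed bounds on the rescaled metric, its inverse and the graph function, with their derivatives up to order $8$. We let $|v|_k$ be the $C^{k,1/2}$ norm on the patch, with the variables rescaled but not the values. Thus $|v|_k$ controls $\ell^j|\nabla^jv|$ for $j\le k$. Two patches are {\em $\sigma$-close} if their rescaled metrics and graph functions differ by at most $\sigma$ in $C^{6,1/2}$. A patch is {\em $\sigma$-flat} if it is $\sigma$-close to a plane in Euclidean space.

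\begin{lemma}\label{scaling}
The following hold on a patch of size $\ell$, provided that $\sigma$, $|v|_2/\ell$ and $|v'|_2/\ell$ are small.
\begin{itemize}
\item[(a)] $|Q_F(v)-Q_F(v')|_0\le C\ell^{-3}(|v|_2+|v'|_2)\,|v-v'|_2$.
\item[(b)] If $F'$ is $\sigma$-close to $F$, then $|H_F-H_{F'}|_0\le C\sigma\ell^{-1}$ and $|(L_F-L_{F'})v|_0\le C\sigma\ell^{-2}|v|_2$.
\item[(c)] Suppose that the patch is $\sigma$-flat. If $|v|_2,|v'|_2\le\sigma\ell$, then (a) holds with $C\sigma$ in place of $C$. If $|u|_6\le\sigma\ell$, then pointwise
\[
|(L_{F_u}-L_F)v|\le C\sigma\ell^{-1}|u|_6\sum_{j=0}^2\ell^{j-2}|\nabla^jv| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Rescale to $\ell=1$. Then (a) and (b) follow from Taylor's formula. For a plane in Euclidean space, reflection in the plane shows that $\cH_F(v)$ is odd in $v$ and that $L_{F_u}$ is even in $u$. So the second derivative of $\cH_F$ and the first derivative of $u\mapsto L_{F_u}$ vanish at $0$. Under the assumptions of (c) these derivatives are therefore $O(\sigma)$.
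\end{proof}

We use Aronszajn's unique continuation theorem \cite{Ar} in this form: if $L$ is a connection Laplacian plus a smooth endomorphism on a connected manifold, then a solution of $Lv=0$ which vanishes on a nonempty open set is zero. We also use the standard bounds for the kernel $\Gamma$ of $L^{-1}$, when $L$ is invertible on a closed $n$-manifold. Let $\omega$ be the area of $S^{n-1}$, and put $\Phi(r)=r^{2-n}/((2-n)\omega)$ for $n\ge3$ and $\Phi(r)=\omega^{-1}\log r$ for $n=2$. Then
\begin{equation}\label{green}
|\nabla^j\Gamma(y,x)|\le C\dist(x,y)^{2-n-j},\qquad j=0,1,2,
\end{equation}
with an extra logarithm if $n=2$ and $j=0$. In normal coordinates and a radially parallel frame at a point $p$,
\begin{equation}\label{green2}
\Gamma(x,p)=\Phi(|x|)I+\Gamma_p+O(|x|^{5/2-n}),
\end{equation}
where the matrices $\Gamma_p$ are bounded.

The second part of the next lemma is the Lax--Malgrange duality argument.

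\begin{lemma}\label{runge}
Let $F$ be an immersion of a closed connected $n$-manifold, and let $O$ be a nonempty open subset of that manifold. There is $\chi\in C_c^\infty(O)$ such that $L_F-\chi$ is invertible. The sections $(L_F-\chi)^{-1}e$, with $e$ smooth and supported in $O$, have arbitrary $1$-jets at any finite set of points outside $\overline O$.
\end{lemma}

\begin{proof}
Take $0\le\chi_1\in C_c^\infty(O)$, not identically zero. By unique continuation, $\int\chi_1|v|^2$ is positive definite on $\ker L_F$. Hence $L_F-t\chi_1$ is invertible for small $t>0$, and we put $\chi=t\chi_1$.

If the second claim fails, some nonzero distribution $\lambda$ of order at most one, supported on the finite set, annihilates all these sections. Then $(L_F-\chi)^{-1}\lambda$ vanishes on $O$, and hence off the finite set. It is integrable by (\ref{green}), so it is zero. This contradicts $\lambda\ne0$.
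\end{proof}

\section{The Jacobi operator of a catenoid}\label{catenoids}
Let $h(r)=\int_1^r(t^{2n-2}-1)^{-1/2}dt$. Given $a,b\in\R^{m-n}$ with $a\ne0$, put $\tau_a=(|a|/\omega)^{1/(n-1)}$. The {\em catenoid} $\cC(a,b)\subset\R^n\times\R^{m-n}$, of waist radius $\tau_a$, is the minimal submanifold formed by the two graphs
\[
c^\pm(x)=z\pm\tau_a\,h(|x|/\tau_a)\,\frac a{|a|},\qquad |x|\ge\tau_a .
\]
The vector $z$ is determined by the requirement
\begin{equation}\label{end}
c^+(x)=a\Phi(|x|)+b+O\bigl(\tau_a(\tau_a/|x|)^{3n-4}\bigr).
\end{equation}
It satisfies $|z-b|\le C\tau_a(1+|\log\tau_a|)$. The catenoid is covered by patches of size $r=|x|$. Its tangent plane makes an angle $\alpha$ with $\R^n$, where $\sin\alpha=(\tau_a/r)^{n-1}$.

\begin{lemma}\label{cat}
Let $\cC$ be a catenoid of waist radius $1$, and let $\Lambda\ge2$. Let $w$ be one of the following weights:
\begin{itemize}
\item[(I)] $w=r^{2-n}$ on the sheet $c^+$ and $w=r$ on the sheet $c^-$;
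\item[(II)] $w=r$ on both sheets.
\end{itemize}
On $\cC\cap\{r\le\Lambda\}$ there is a linear solution operator $E\mapsto v$ for $L_\cC v=E$ with
\[
\sup w^{-1}|v|_2\le C(\log\Lambda)^3\sup w^{-1}r^2|E|_0 .
\]
\end{lemma}

\begin{proof}
We separate variables as in \cite{FP}. The catenoid is $\R\times S^{n-1}$ with the metric $r^2(ds^2+g_{S^{n-1}})$, where $r^{n-1}=\cosh((n-1)s)$. We let $c^+$ correspond to $s\le0$. Its normal bundle splits into the normal line inside the affine span of $\cC$ and $m-n-1$ constant directions. Put $\mu_k=k+(n-2)/2$ and $y=r^{\mu_0}v$. On each summand the equation becomes
\[
y_{ss}+\Delta_{S^{n-1}}y-\mu_0^2y+Vy=e:=r^{\mu_0+2}E .
\]
Here $V=\frac14n(3n-2)r^{2-2n}$ on the first summand and $V=-\frac14n(n-2)r^{2-2n}$ on the others. On spherical harmonics of degree $k$ the operator is $\partial_s^2-\mu_k^2+V$.

After normalizing and extending $E$, we may assume that $e$ is supported in $|s|\le S$, where $S\le C\log\Lambda$, and that $|e|\le\varpi$. In case (II), $\varpi(s)=\exp(\mu_1|s|)$. In case (I), $\varpi(s)=\exp(\mu_0s)$ for $s\le0$ and $\varpi(s)=\exp(\mu_1s)$ for $s\ge0$. By local elliptic estimates it is enough to find a solution with $\|y(s,\cdot)\|_{L^2}\le CS^3\varpi(s)$ for $|s|\le S$.

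{\em Degrees $k\ge2$.} The operator $-\partial_s^2+\mu_1^2-V$ is nonnegative. This is clear if $V\le0$; on the first summand it holds because horizontal translations give the positive solution $r^{-n/2}$. Hence the Green functions $g_k$ of $-\partial_s^2+\mu_k^2-V$ satisfy
\[
0<g_k(s,s')\le g_2(s,s')\le C\exp(-\mu_2|s-s'|).
\]
Since $\varpi(s')\le\varpi(s)\exp(\mu_1|s-s'|)$, Minkowski's inequality bounds the total contribution of these degrees by $C\varpi$.

{\em Degrees $k=0,1$.} As $V$ decays exponentially, the fundamental matrix from $s'$ to $s$ is at most $CS^2\exp(\mu_k|s-s'|)$ on $[-S,S]$. In case (II) we take zero initial data at $s=0$. In case (I) with $k=0$ we take zero initial data at $s=-S$. Both choices give $|y|\le CS^3\varpi$.

In case (I) with $k=1$, choose homogeneous solutions $y_\pm=O(\exp(\pm\mu_1s))$ on $s\le0$ with $y_+y_-'-y_-y_+'=1$. Then
\[
y(s)=y_+(s)\int_s^0y_-e+y_-(s)\int_{-\infty}^sy_+e
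\]
is a solution, and $|y|+|y'|\le C\varpi$ on $s\le0$ because $\mu_0<\mu_1$. Its continuation to $[0,S]$ is bounded by $CS^3\varpi$.
\end{proof}

\section{Thin spheres along a level set}\label{spheres}
Let $Y=S^n$. Fix an open set $R\subset Y$, the {\em rims}, consisting of two bands between parallels, with disjoint closures that miss the poles.

\begin{definition}
A {\em model} is a pair $(G,q)$, where $G\colon Y\to X$ is an immersion with $\supp H_G\subset R$ and $q\in Y\bs\overline R$. It is {\em based at $(x,T)$} if $G(q)=x$ and $dG(T_qY)=T$. A family of models is {\em bounded} if the maps $G$ lie in a $C^\infty$-compact set of immersions, the sets $\supp H_G$ lie in a compact subset of $R$, and the points $q$ lie in a compact subset of $Y\bs\overline R$.
\end{definition}

For each $x\in X$, each $n$-plane $T\subset T_xX$ and each unit vector $\xi\in T_xX$, choose an $n$-plane $\Pi=\Pi(T,\xi)$ with
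\[
\Pi\perp\xi,\qquad\dim(T+\Pi)\le n+1 .
\]
To find one, intersect $\xi^\perp$ with an $(n+1)$-dimensional space containing $T$.

\begin{lemma}\label{model}
Let $K\subset X$ be compact and let $A>0$. For every sufficiently small $\e>0$ there is a bounded family of models with the following property. Let $x\in K$, let $T$, $\xi$, $\Pi$ be as above, and let $\kappa$ be a traceless quadratic form on $\Pi$ of norm at most $A$. Then the family contains a model $(G,q)$ based at $(x,T)$ such that every point of $G(Y)$ has the form
\begin{equation}\label{shape}
\exp_x\bigl(y+\kappa(y)\xi+e\bigr),\qquad y\in\Pi,\quad|y|\le3\e,\quad|e|\le\e^{5/2},
\end{equation}
with $|y|\ge\e$ for the points of $G(\overline R)$.
\end{lemma}

We call $\e$ the {\em size} of these models.

\begin{proof}
Identify $T_xX$ isometrically with $\R^m$ so that $\Pi=\R^n$ and $T\subset\R^{n+1}$. Let $r$ be the length of the $\R^n$ component and $t$ the $(n+1)$st coordinate. Put $\delta=\e^4$. Let $Y_0\subset\R^{n+1}$ consist of the part $\{r\le2\}$ of the catenoid of waist radius $\delta$ centered at $0$, and the two discs $\{r\le2,\ t=\pm\e^3\}$. Join each boundary component of the catenoid to one of the discs inside $\{2\le r\le3,\ |t|\le\e^3\}$. This gives a smooth sphere of revolution, which we identify with $Y$ so that $R=\{r>1\}$.

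On the part $r\le\e^2$ of the catenoid, every hyperplane of $\R^{n+1}$ with $\sin\alpha\ge\e^{2n-2}$ occurs as a tangent plane. So there is a point $q$ in this part whose pointed tangent plane $j_0=(q,T_qY)$ is within $C\e^2$ of $j_*=(0,T)$. Let $J$ be the closed coordinate ball of radius $\e^{7/4}$ about $j_0$ in the space of pointed $n$-planes of $\R^m$. For $j\in J$ choose a rigid motion $\Theta_j=\mathrm{id}+O(\e^{7/4})$ which takes $j_0$ to $j$ and depends continuously on $j$.

Extend $\kappa$ to $\R^m$ by orthogonal projection to $\Pi$, and put
\[
\Psi(z)=\exp_x\bigl(\e z+\e^2\kappa(z)\xi\bigr),\qquad |z|\le4 .
\]
Let $\gamma$ be $\e^{-2}$ times the metric pulled back by $\Psi$. It differs from the Euclidean metric by $O(\e|z|)$, and its Christoffel symbols are $\e\,\nabla^2\kappa\otimes\xi+O(\e^2)$. The corresponding estimates hold for derivatives.

We use patches of size $\ell=r$ on the catenoid and $\ell=1$ on the discs. On $\Theta_j(Y_0)$ the Euclidean second fundamental form is traceless and $O(\delta\ell^{-2})$, the tangent plane is within $C(\delta/\ell+\e^{7/4})$ of $\Pi$, and $|z|\le C(\ell+\e^{7/4})$. Since $\tr_\Pi\kappa=0$, the mean curvature $H$ with respect to $\gamma$ satisfies
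\[
\ell|H|_0\le C\e(\ell+\e^{7/4})\frac\delta\ell+C\e\ell\Bigl(\frac\delta\ell+\e^{7/4}\Bigr)+C\e^2\le C\e^2 .
\]

Consider the norms $\sup\ell^{-1}|v|_2$ and $\sup\ell|E|_0$. The Euclidean Jacobi operator on $Y_0$ has a right inverse of norm $O(|\log\e|^3)$, by Lemma \ref{cat} (II) on the catenoid and by the Dirichlet problem on the discs. By Lemma \ref{scaling} (b) the Jacobi operator for $\gamma$ differs from it by $O(\e)$, so it has a right inverse $\mathcal S$ with the same bound. By Lemma \ref{scaling} (a), the map $E\mapsto-H-Q(\mathcal SE)$ is a contraction of a ball of radius $C\e^2$. Its fixed point gives a $\gamma$-minimal normal graph $v$ over $\Theta_j(Y_0)$, continuous in $j$, with
\[
|v|_2\le C\e^2|\log\e|^3\ell .
\]

The pointed tangent plane $\Xi(j)$ of this graph at $q$ is within $C\e^2|\log\e|^3$ of $j$. Hence $j\mapsto j-\Xi(j)+j_*$ maps $J$ to itself, and Brouwer's theorem gives $j$ with $\Xi(j)=j_*$. For this $j$, cut $v$ off in $\{3/2\le r\le7/4\}$, and let $G$ be the composition of the resulting graph over $\Theta_j(Y)$ with $\Psi$. Then $(G,q)$ is based at $(x,T)$, and (\ref{shape}) holds with $e=O(\e^{11/4})$. For fixed $\e$, interior elliptic estimates show that these models form a bounded family.
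\end{proof}

\section{Gluing along many small necks}\label{necks}
From now on $M$ is closed and connected. An {\em admissible pair} $(f,W)$ consists of an immersion $f\colon M\to X$ and a nonempty open set $W\supset\supp H_f$ with smooth, possibly empty, boundary.

\begin{proposition}\label{gluing}
Let $(f,W)$ be admissible. For each $p\in W$ let $(G_p,q_p)$ be a model based at $(f(p),df(T_pM))$, and assume that these models form a bounded family. Given $\eta>0$, there are a finite set $P\subset W$ meeting every component of $W$, disjoint closed balls $B_p\subset W$ of diameter less than $\eta$ about the points $p\in P$, and an admissible pair $(f',W')$ such that
\begin{itemize}
\item[(i)] $W'=\bigcup_{p\in P}R_p$, where $R_p\Subset\operatorname{int}B_p$ is a copy of $R$;
\item[(ii)] $f'(B_p)$ lies within $\eta$ of $G_p(Y)$, and $f'(\overline R_p)$ lies within $\eta$ of $G_p(\overline R)$;
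\item[(iii)] $f'$ is $\eta$-close to $f$ in $C^1$ on $M\bs\bigcup_p\operatorname{int}B_p$, and in a given $C^k$ norm on a given compact subset of $M\bs\overline W$.
\end{itemize}
\end{proposition}

No continuity of $G_p$ in $p$ is assumed. The proof occupies the rest of this section.

Give $M$ the metric induced by $f$. For a small parameter $d>0$ put
\[
\tau=d^{n/(n-1)},\qquad r_0=\sqrt{\tau d},\qquad\theta=\frac\tau{r_0}=\frac{r_0}d=d^{1/(2n-2)} .
\]
Note that $d^2\le\tau$ and $d^{1/n}\le\theta$. Constants may depend on $f$, $W$ and the family of models, but not on $d$ or $p$. We write $A\lesssim B$ for $A\le C|\log d|^CB$. All errors will carry a factor $\theta$, which absorbs these logarithms.

Let $P$ be a maximal $d$-separated subset of $\{x\in W\colon\dist(x,M\bs W)\ge d\}$. On $M$ put
\begin{equation}\label{weights}
r=\dist(\cdot,P),\qquad\ell=\min(r,d),\qquad w=d^n\ell^{2-n}.
\end{equation}
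Near $p\in P$ we use normal coordinates $x$ on $M$ and a radially parallel orthonormal normal frame. Let $A_p=\{r_0/2\le|x|\le4r_0\}$. By Lemma \ref{runge} fix $\chi\in C_c^\infty(W)$ such that $L_0=L_f-\chi$ is invertible.

\begin{lemma}\label{charges}
Let $E$ be a normal section with $|E|\le1$ which vanishes outside $W$. There are normal vectors $a_p$ at the points $p\in P$, linear in $E$ and with $|a_p|\le Cd^n$, such that $u=L_0^{-1}(E+\sum a_p\delta_p)$ satisfies
\begin{equation}\label{expansion}
|u|\lesssim w\ \text{ on }\{r\ge\tau\},\qquad|u-a_p\Phi(|x|)-b_p|\lesssim\theta w\ \text{ on }A_p,
\end{equation}
for some vectors $b_p$ with $|b_p|\lesssim d^2$. If linearity is not required, one can also arrange that $|a_p|\ge d^n/C$ for all $p$.
\end{lemma}

\begin{proof}
Since $bW$ is smooth, within distance $Cd$ of each $x\in W$ there are $n+1$ points of $P\bs\{x\}$ which span, in normal coordinates at $x$, a simplex of volume at least $d^n$. Choose them measurably in $x$. For a vertex $p$, let $\lambda_p(x)$ be the corresponding barycentric coordinate of $x$ times parallel transport from $p$ to $x$. For other $p$ put $\lambda_p(x)=0$. Then $|\lambda_p|\le C$, and Taylor's formula gives, for any normal section $\phi$,
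\[
\Bigl|\phi(x)-\sum_p\lambda_p(x)\phi(p)\Bigr|\le Cd^2\sup_{B(x,Cd)}|\nabla^2\phi| .
\]
Set $a_p=-\int_W\lambda_p^*E$. If $\Gamma$ is the kernel of $L_0^{-1}$, then
\[
u(y)=\int_W\Bigl(\Gamma(y,x)-\sum_p\Gamma(y,p)\lambda_p(x)^*\Bigr)E(x)\,dx .
\]
Take $C'$ large. Where $\dist(x,y)\ge C'd$ the integrand is $O(d^2\dist(x,y)^{-n})$, so this region contributes $\lesssim d^2$. In the remaining region we estimate the terms separately by (\ref{green}). This gives the first bound in (\ref{expansion}).

The same argument gives $|u-\Gamma(\cdot,p)a_p|\lesssim d^2$ on $B(p,d/2)$. There $L_0$ of this difference is $E$, so its gradient is $\lesssim d$ on $B(p,d/4)$. On $A_p$ it is therefore constant up to an error $\lesssim dr_0=\theta d^2\le\theta w$. Together with (\ref{green2}) and $r_0^{1/2}\le\theta$, this gives the second bound.

These estimates are unchanged if we add to $\sum a_p\delta_p$ the measures
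\[
t_p\delta_p-\sum_{p'\ne p}\lambda_{p'}(p)^*t_p\,\delta_{p'},\qquad p\in P,\quad|t_p|\le d^n ,
\]
since the integral is then replaced by a sum over a $d$-separated set. Divide $P$ into a bounded number of classes $P_1,P_2,\ldots$ so that within each class these measures have disjoint supports. Fix a small constant $\gamma>0$. For $j=1,2,\ldots$ in turn and for $p\in P_j$, take $t_p$ of length $\gamma^jd^n$ in the direction of the current charge at $p$ (in any direction if that charge is zero). The charge at $p$ then has length at least $\gamma^jd^n$. Later classes change it by at most $C\sum_{i>j}\gamma^id^n\le\frac12\gamma^jd^n$.
\end{proof}

\subsection*{The approximate solution}
Lemma \ref{charges} gives $u$ satisfying (\ref{expansion}), with
\[
L_0u=-H_f+\sum a_p\delta_p,\qquad d^n/C\le|a_p|\le Cd^n .
\]
By Schauder estimates on patches of size $\ell$, the bounds (\ref{expansion}) also hold in the norms $|\cdot|_k$, on $\{r\ge r_0\}$ and on $\{r_0\le r\le2r_0\}$ respectively.

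Near $f(p)$ we use the coordinates $(x,t)\mapsto\exp_{f(x)}t$ on $X$. In them the metric is Euclidean at the origin, $f$ is the plane $t=0$, and $G_p$ near $q_p$ is a graph $t=g_p(x)=O(|x|^2)$. Let $\cC_p=\cC(a_p,b_p)$, with sheets $c_p^\pm$. Its waist radius is comparable to $\tau$, and $|c_p^\pm|\lesssim\tau$ for $|x|\le d$. By (\ref{end}) and (\ref{expansion}),
\begin{equation}\label{match}
|u-c_p^+|_k\lesssim\theta w,\qquad|g_p-c_p^-|_k\lesssim\theta r_0\qquad\text{on }\{r_0\le|x|\le2r_0\}.
\end{equation}
Let $\beta$ be a fixed cutoff function of $|x|/r_0$, equal to $0$ for $|x|\le r_0$ and to $1$ for $|x|\ge2r_0$. The two sheets
\[
(1-\beta)c_p^++\beta u,\qquad(1-\beta)c_p^-+\beta g_p
\]
join $f_u$ to $G_p$. Doing this for all $p\in P$ gives an immersion $F$ of a connected sum $\Sigma$ of $M$ with copies of $Y$.

The waists divide $\Sigma$ into $\Sigma^+$, which is $M$ with small balls removed, and pieces $\Sigma_p^-$, each of which is $Y$ with a small ball removed. On $\Sigma^+$ we keep the functions (\ref{weights}). On $\Sigma_p^-$ we put $\ell=w=|x|$ near $q_p$ and continue by a fixed small constant. At the waists all these functions are comparable to $\tau$. Everywhere $w\le C\ell$, and $F$ is covered by patches of size $\ell$.

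The {\em neck} $N_p$ is the part $\{|x|\le d/3\}$ of the two sheets. With $\sigma\lesssim\theta$, the immersion $F$ is $\sigma$-close to the Euclidean catenoid $\cC_p$ on $N_p$, to $f$ on $\Sigma^+\cap\{\ell\ge r_0\}$, and to $G_p$ on $\Sigma_p^-\cap\{\ell\ge r_0\}$. Let $L$ denote $L_{\cC_p}$, $L_0$ or $L_{G_p}$ on the respective set. Lemma \ref{scaling} (b) gives
\begin{equation}\label{compare}
|(L_F-L)v|_0\lesssim\theta\ell^{-2}|v|_2 .
\end{equation}

We need better estimates on $M\bs W$, where there are no necks. On that set put $s=d+\dist(\cdot,W)$. As $bW$ is smooth,
\begin{equation}\label{layer}
\|d^4s^{-2}\|_{L^n(M\bs W)}\le Cd^{2+1/n}\le C\theta d^2 .
\end{equation}
On patches of size a small multiple of $s$, the immersion $f$ is $Cs$-flat and $L_fu=0$, so $|u|_6\lesssim d^2\le s^2$. Lemma \ref{scaling} (c) therefore gives, on $M\bs W$,
\begin{equation}\label{core}
|H_F|\lesssim d^4s^{-2},\qquad|(L_F-L_0)v|\lesssim d^2\sum_{j=0}^2s^{j-2}|\nabla^jv| .
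\end{equation}

Choose a nonempty smoothly bounded open set $R_0\Subset R$ containing all the sets $\supp H_{G_p}$. Let $\Sigma^0$ be $\Sigma$ with the copies of $R_0$ removed. For normal sections $v$ over $\Sigma$ and $E$ over $\Sigma^0$ put
\[
\|v\|=\sup w^{-1}|v|_2,\qquad\|E\|_*=\sup w^{-1}\ell^2|E|_0+d^{-2}\|E\|_{L^n(M\bs W)} .
\]

\begin{lemma}\label{error}
We have $\|H_F\|_*\lesssim\theta$. If $\|v\|$ and $\|v'\|$ are small, then
\[
\|Q_F(v)-Q_F(v')\|_*\lesssim(\|v\|+\|v'\|)\,\|v-v'\| .
\]
\end{lemma}

\begin{proof}
Where $\ell\le2r_0$, Lemma \ref{scaling} (b) shows that the mean curvature of $\cC_p$ in the metric of $X$ is $\lesssim1\le C\theta w\ell^{-2}$. By (\ref{match}), the interpolation adds $\lesssim\theta w\ell^{-2}$. On the rest of $\Sigma_p^-\cap\Sigma^0$ we have $H_F=0$. On the rest of $\Sigma^+$ we have $\cH_f(u)=\chi u+Q_f(u)$ and $w\le\theta\ell$, so
\[
|H_F|_0\lesssim w+\ell^{-3}w^2\lesssim\theta w\ell^{-2}.
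\]
The $L^n$ term is covered by (\ref{layer}) and (\ref{core}).

In the second assertion, the supremum is estimated by Lemma \ref{scaling} (a) and $w\le C\ell$. On $M\bs W$ we have $\ell=d$ and $w=d^2$, and $F$ is $\sigma$-flat with $\sigma\lesssim d$. There Lemma \ref{scaling} (c) gives the factor $d\cdot d^{-3}\cdot d^4=d^2$ needed for the $L^n$ term.
\end{proof}

\subsection*{The linearized equation}

\begin{lemma}\label{inverse}
For small $d$ there is a linear operator $\mathcal S$ such that $L_F\mathcal SE=E$ on $\Sigma^0$ and $\|\mathcal SE\|\lesssim\|E\|_*$.
\end{lemma}

\begin{proof}
Let $\|E\|_*\le1$. Write $E_1\approx E_2$ if $\|E_1-E_2\|_*\lesssim\theta$. By the Neumann series it is enough to construct, linearly in $E$, a section $v$ with $\|v\|\lesssim1$ and $L_Fv\approx E$. Let $\zeta_p$ be a fixed cutoff function of $|x|/d$ on $N_p$, equal to $1$ for $|x|\le d/6$ and to $0$ for $|x|\ge d/4$.

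{\em Step 1: the necks.} After rescaling, Lemma \ref{cat} (I) gives $v_p$ on $N_p$ with $L_{\cC_p}v_p=E$ and $|v_p|_2\lesssim w$. Put $v^1=\sum\zeta_pv_p$ and
\[
E^1=\Bigl(1-\sum\zeta_p\Bigr)E-\sum[L_{\cC_p},\zeta_p]v_p .
\]
By (\ref{compare}), $L_Fv^1\approx E-E^1$. Moreover $\|E^1\|_*\lesssim1$, and $E^1=0$ where $\ell\le d/6$. Let $E^+$ and $E_p^-$ be the parts of $E^1$ on $\Sigma^+$ and on $\Sigma_p^-$.

{\em Step 2: the manifold $M$.} Regard $E^+$ as a section over $M$; it is $\lesssim1$. Apply the linear version of Lemma \ref{charges} to $1_WE^+$ to obtain a section $v'$ and charges $a_p'$. Let $v''=L_0^{-1}(1_{M\bs W}E^+)$. The $L^n$ term of the norm gives
\[
\sup|v''|\le C\|v''\|_{W^{2,n}}\lesssim d^2 .
\]
Since $L_0v''=0$ on $B(p,d)$, the oscillation of $v''$ on $B(p,4r_0)$ is $\lesssim\theta d^2$. The sum $v^+=v'+v''$ solves $L_0v^+=E^+$ off $P$. Schauder estimates give $|v^+|_2\lesssim w$ for $r\ge r_0$, and
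\[
|v^+-a_p'\Phi(|x|)-b_p'|_2\lesssim\theta w\quad\text{for }r_0\le|x|\le2r_0 .
\]
Here $|a_p'|\lesssim d^n$ and $|b_p'|\lesssim d^2$, and both are linear in $E$.

Let $J_p$ be the normal velocity at $t=0$ of the family $\cC(a_p+ta_p',b_p+tb_p')$, so that $L_{\cC_p}J_p=0$. The lower bound on $|a_p|$ gives $|a_p'|\lesssim|a_p|$, and hence $|J_p|_2\lesssim\tau$ on $N_p$. On the sheet $c_p^+$, away from the waist, differentiation of (\ref{end}) shows that $J_p$ is the normal part of $a_p'\Phi+b_p'$ up to an error $\lesssim\tau(\tau/r)^{3n-4}$. Thus $|J_p|_2\lesssim w$ on $N_p$, and $|v^+-J_p|_2\lesssim\theta w$ for $r_0\le r\le2r_0$. Put
\[
v^2=(1-\beta)J_p+\beta v^+\ \text{ on }\Sigma^+,\qquad v^2=\zeta_pJ_p\ \text{ on }\Sigma_p^- .
\]

We claim that $L_Fv^2\approx E^+$. For the supremum in the norm this follows from (\ref{compare}) and the preceding estimates; the cutoff $\zeta_p$ contributes $\lesssim\tau/d=\theta^2$. For the $L^n$ term we apply (\ref{core}) to $v^+$. Where $s\le2d$ we have $|\nabla^jv^+|\lesssim d^2s^{-j}$. Where $s\ge2d$ the same bound holds for $v'$, by interior estimates for $L_0v'=0$. These contributions are $\lesssim d^4s^{-2}$, and (\ref{layer}) applies. The contribution of $v''$ has $L^n$ norm
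\[
\lesssim d^2\|\nabla^2v''\|_{L^n}+d\,\|\nabla v''\|_{L^n}+\|d^4s^{-2}\|_{L^n}\lesssim\theta d^2 .
\]
This proves the claim.

{\em Step 3: the spheres.} Extend $E_p^-$ over $R_0$ by a bounded linear extension operator, and regard it as a section over $Y$. It is $\lesssim1/\ell$ and vanishes for $|x|\le d/6$. Apply Lemma \ref{runge} to $G_p$ and $O=R_0$ to obtain a function $\chi_p$. Invertibility and surjectivity onto the $1$-jets at $q_p$ are open conditions. Since the family of models is bounded, we can therefore make all constants independent of $p$.

By (\ref{green}), the section $(L_{G_p}-\chi_p)^{-1}E_p^-$ has $C^1$ norm $\lesssim1$. Subtract from it a section given by Lemma \ref{runge} with the same $1$-jet at $q_p$. The result $v_p^-$ solves $L_{G_p}v_p^-=E_p^-$ on $Y\bs R_0$, has zero $1$-jet at $q_p$, and satisfies $|v_p^-|_2\lesssim\ell$. The equation is homogeneous for $|x|\le d/6$, so $|\nabla^jv_p^-|\lesssim d^{1-j}$ for $j=2,3$ and $|x|\le d/12$. Hence, for $r_0\le|x|\le2r_0$,
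\[
|v_p^-|_2\lesssim r_0^2/d=\theta r_0 .
\]
It follows that $v^3=\sum\beta v_p^-$ satisfies $L_Fv^3\approx\sum E_p^-$.

The section $v=v^1+v^2+v^3$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gluing}]
By Lemmas \ref{error} and \ref{inverse}, for small $d$ the map $E\mapsto-H_F-Q_F(\mathcal SE)$ is a contraction of the ball $\|E\|_*\le\theta^{1/2}$. Its fixed point gives $v$ with $\|v\|\lesssim\theta^{1/2}$ and $\cH_F(v)=0$ on $\Sigma^0$. As $w\le C\ell$, the map $F_v$ is an immersion. By elliptic regularity it is smooth in the interior of $\Sigma^0$. A $C^1$-small change on a compact subset of the rims makes it smooth everywhere.

Let $B_p=\overline{B(p,d/3)}$. Since $Y$ is the standard sphere, there is a diffeomorphism $M\to\Sigma$ which is the identity outside the balls $B_p$ and takes $B_p$ onto $N_p\cup\Sigma_p^-$. Let $f'$ be its composition with $F_v$, and let $R_p$ correspond to the rims of $\Sigma_p^-$. Then (i) holds, and so does (ii) for small $d$.

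Outside the balls we have $\ell\ge d/3$ and $|u|_2+|v|_2\lesssim d^2$, which gives the $C^1$ estimate in (iii). On compact subsets of $M\bs\overline W$ we have $u\to0$ smoothly and $v\to0$ in $C^2$ as $d\to0$. Interior estimates for $\cH_F(v)=0$ then show that $v\to0$ smoothly there.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{proof}
Call $(f',W')$ a {\em refinement} of an admissible pair $(f,W)$ if it is obtained by one or more applications of Proposition \ref{gluing}. In all refinements below, the tolerance $\eta$ of each application can be chosen arbitrarily small. So we may always require that $f'$ be as close to $f$ as we wish in $C^1$ on $M\bs W$, and in $C^k$ on a given compact subset of $M\bs\overline W$. We may also require that $\overline{W'}$ be covered by finitely many arbitrarily small disjoint closed balls in $W$.

\begin{lemma}\label{length}
For every admissible pair $(f,W)$ and every $\eta>0$ there is a refinement $(f',W')$ such that $\dist(f,f')<\eta$ on $M$, and every path from $M\bs W$ to $\overline{W'}$ has length greater than $1$ in the metric induced by $f'$.
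\end{lemma}

\begin{proof}
Decrease $\eta$ so that the closed $\eta$-neighborhood $K$ of $f(M)$ is compact and $\eta$ is less than the injectivity radius along $K$. Apply Proposition \ref{gluing} once, with models from Lemma \ref{model} of very small size. We obtain $(f_0,W_0)$ such that $\dist(f,f_0)<\eta/10$ and $f_0(\overline U)$ has diameter less than $\eta/10$ for each component $U$ of $W_0$. Choose $o_U\in f_0(U)$ and put $\sigma_U=\dist(o_U,\cdot)^2$.

Let $N$ be a large integer and $\e=2/N$. We construct successive refinements $(f_i,W_i)$, $1\le i\le N$, with $f_i(\overline U)\subset B(o_U,\eta/3)$. Given $p\in W_i\cap U$, take the model of size $\e$ based at $(f_i(p),df_i(T_pM))$, with $\kappa=0$ and $\xi$ parallel to $\nabla\sigma_U$. If this gradient vanishes, $\xi$ is arbitrary. Since $d\sigma_U$ vanishes on $\Pi$, (\ref{shape}) gives
\[
\sigma_U\le\sigma_U(f_i(p))+C\e^2\quad\text{on }G_p(Y),
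\]
where $C$ is independent of $i$ and $N$. Proposition \ref{gluing} now gives $(f_{i+1},W_{i+1})$ with
\[
\max_{\overline U}\sigma_U\circ f_{i+1}\le\max_{\overline U}\sigma_U\circ f_i+2C\e^2 .
\]
The total increase is at most $8C/N$, so for large $N$ the images stay in $B(o_U,\eta/3)$. The changes outside $W_0$ are arbitrarily small, and thus $\dist(f,f_N)<\eta$.

In the step from $i$ to $i+1$, the set $f_{i+1}(bB_p)$ is arbitrarily close to $f_i(p)$. By (\ref{shape}), its distance from $f_{i+1}(bR_p)$ exceeds $\e/2$. Both $bB_p$ and $bR_p$ lie in $M\bs W_{i+1}$, so this inequality can be preserved in all later steps. Consider a path from $M\bs W$ to $\overline{W_N}$. Between its first visits to $\overline{W_i}$ and to $\overline{W_{i+1}}$, it passes from some $bB_p$ to $bR_p$. Its $f_N$-length therefore exceeds $N\e/2=1$.
\end{proof}

\begin{lemma}\label{generic}
If $m>2n$ and $(f,W)$ is admissible, then $f$ is a $C^\infty$ limit of immersions $f'$ which are injective on $M\bs W$ and satisfy $\supp H_{f'}\subset W$.
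\end{lemma}

\begin{proof}
Take $O\Subset W$ and $\chi$ as in Lemma \ref{runge}. For a small smooth section $e$ supported in $O$, the implicit function theorem gives a solution $v(e)$ of $\cH_f(v)-\chi v=H_f+e$. The mean curvature of $f_{v(e)}$ is supported in $W$. These maps have no double points in a fixed neighborhood of the diagonal of $M\times M$.

The remaining pairs of points of $M\bs W$ form a compact set. By Lemma \ref{runge}, there is a finite dimensional space of sections $e$ for which $(z,z',e)\mapsto(f_{v(e)}(z),f_{v(e)}(z'))$ is a submersion near this set and $e=0$. Since $2n<m$, Sard's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Choose $W_0\Subset W$ so that $(f_0,W_0)$ is admissible. Apply Lemma \ref{length} repeatedly, each time followed by Lemma \ref{generic} if $m>2n$. We obtain admissible pairs $(f_j,W_j)$ such that
\begin{itemize}
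\item[(a)] $\overline{W_{j+1}}$ is covered by finitely many disjoint closed balls in $W_j$, of diameter less than $2^{-j}$ in a fixed metric, and each component of $W_j$ contains at least two components of $W_{j+1}$;
\item[(b)] every path from $M\bs W_j$ to $\overline{W_{j+1}}$ has $f_{j+1}$-length greater than $1$;
\item[(c)] $\sum_j\sup_M\dist(f_j,f_{j+1})$ is as small as we wish.
\end{itemize}

By (a), $Z=\bigcap_j\overline{W_j}$ is a Cantor set, and $M\bs Z$ is an increasing union of complements of finitely many disjoint balls. This gives (ii). By (c), the maps $f_j$ stay in a compact neighborhood of $f_0(M)$ and converge uniformly to a continuous map $f$.

At each stage we make $f_{j+1}$ very close to $f_j$ in $C^1$ on $M\bs W_j$, and in $C^{k+j}$ on $M\bs W_{j-1}$, where $W_{-1}=W$. If these tolerances decrease quickly enough, then $f_j\to f$ smoothly on compact subsets of $M\bs Z$, and on $M\bs W_j$ the metric induced by $f$ is at least one quarter of that induced by $f_j$. So $f$ is a minimal immersion on $M\bs Z$. Injective immersions of a compact manifold are $C^1$-stable, so for $m>2n$ we can also keep $f$ injective on every $M\bs W_j$.

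A divergent path in $M\bs Z$ starts outside $\overline{W_j}$ for all large $j$, and it visits each of these sets. By (b), between its first visits to $\overline{W_j}$ and to $\overline{W_{j+1}}$ it has $f$-length at least $1/2$. Hence $f$ is complete.
\end{proof}

\section{Proper minimal submanifolds}\label{proper}
In this section $\Omega$ and $\rho$ are as in Theorem \ref{Main2}. The next lemma plays the role of the lifting lemmas in \cite[\S5]{DF}.

\begin{lemma}\label{lift}
Let $0<c_1<c_2$, and let $(f,W)$ be admissible with $f(\overline W)\subset\{\rho>c_1\}$. There is a refinement $(f',W')$ with
\[
f'(\overline W)\subset\{\rho>c_1\},\qquad f'(\overline{W'})\subset\{\rho>c_2\}.
\]
\end{lemma}

\begin{proof}
Let $K=\{c_1\le\rho\le c_2+2\}$. Given $x\in K$ and an $n$-plane $T\subset T_xX$, put $\xi=\nabla\rho/|\nabla\rho|$, $\Pi=\Pi(T,\xi)$, and
\[
\lambda=\frac1{2n}\tr_\Pi\Hess\rho,\qquad\kappa(y)=\frac{\lambda|y|^2-\frac12\Hess\rho(y,y)}{|\nabla\rho|}.
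\]
The forms $\kappa$ are traceless and uniformly bounded. By (\ref{convex}) and compactness, $\lambda\ge\lambda_0>0$. At the point (\ref{shape}) the value of $\rho$ is
\begin{equation}\label{gain}
\rho(x)+\lambda|y|^2+O(\e^{5/2}).
\end{equation}

Fix a small $\e$ and construct successive refinements $(f_i,W_i)$, starting from $(f_0,W_0)=(f,W)$. If $f_i(p)\in K$, use the model of size $\e$ just described. At the other points $p\in W_i$, use models of a common size so small that they lie in $\{\rho>c_2+3/2\}$. Together these form a bounded family. Put
\[
m_i=\min\Bigl\{c_2+1,\ \min_{\overline{W_i}}\rho\circ f_i\Bigr\}.
\]
By (\ref{gain}) and Proposition \ref{gluing}, we can arrange that
\[
\rho\circ f_{i+1}>m_i-C\e^{5/2}\ \text{ on }\overline{W_i},\qquad m_{i+1}\ge\min\bigl\{c_2+1,\ m_i+\tfrac12\lambda_0\e^2\bigr\},
\]
with $C$ independent of $i$ and $\e$. Choose $\e$ so that $m_0-C\e^{5/2}>c_1$. The changes outside $W_i$ are arbitrarily small, so $\rho\circ f_i>c_1$ on $\overline W$ for all $i$. After finitely many steps $m_i>c_2$.
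\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Choose $c_0>0$ with $f_0(\overline W)\subset\{\rho>c_0\}$, and put $c_j=c_0+j$. Repeat the proof of Theorem \ref{Main}, inserting Lemma \ref{lift} before each use of Lemma \ref{length}. Properties (a) and (b) still hold, and (c) is replaced by
\[
f_{j+1}(\overline{W_j})\subset\{\rho>c_j\},\qquad f_{j+1}(\overline{W_{j+1}})\subset\{\rho>c_{j+1}\}.
\]
As before, the sequence converges on $M\bs Z$ to a complete minimal immersion $f$, which is injective if $m>2n$. If the tolerances decrease quickly enough, then $f$ maps $\overline W\bs W_0$ into $\Omega$, and it maps each compact set $\overline{W_j}\bs W_{j+1}$ into $\{\rho>c_j\}$. Thus $\rho(f(z))\to+\infty$ as $z\to Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{domains}]
Every convex domain $D\subset\R^m$ has a smooth convex exhaustion function. To obtain one, exhaust $D$ by convex polytopes $D_j\Subset D_{j+1}$, and sum smooth nonnegative convex functions on $\R^m$ which vanish on $D_j$ and exceed $j$ outside $D_{j+1}$. After adding $|x|^2$ and a constant, we get an exhaustion $\rho$ with positive definite Hessian whose only critical point is its minimum, of value $0$. Put $\Omega=\{\rho>0\}$.

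If $bD$ is strictly $n$-convex, let $t=\dist(\cdot,bD)$ on $D$. For small $t_0>0$ the function $\rho=t^{-1}-t_0^{-1}$ on $\Omega=\{0<t<t_0\}$ satisfies the assumptions of Theorem \ref{Main2}.

In both cases apply that theorem to a small sphere $f_0\colon S^n\to\Omega$, with $W=S^n$. The resulting map into $D$ is proper, so it is an embedding when it is injective.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADFL1} A.\ Alarc\'on, B.\ Drinovec Drnov\v sek, F.\ Forstneri\v c and F.\ J.\ L\'opez, {\em Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves}, Proc.\ London Math.\ Soc.\ 111 (2015), 851--886.
\bibitem{ADFL2} A.\ Alarc\'on, B.\ Drinovec Drnov\v sek, F.\ Forstneri\v c and F.\ J.\ L\'opez, {\em Minimal surfaces in minimally convex domains}, Trans.\ Amer.\ Math.\ Soc.\ 371 (2019), 1735--1770.
\bibitem{AF} A.\ Alarc\'on and F.\ Forstneri\v c, {\em The Calabi--Yau and Sullivan conjectures for minimal surfaces with symmetries}, arXiv:2610.31847.
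\bibitem{ABD} L.\ J.\ Al\'\i as, G.\ P.\ Bessa and M.\ Dajczer, {\em The mean curvature of cylindrically bounded submanifolds}, Math.\ Ann.\ 345 (2009), 367--376.
\bibitem{Ar} N.\ Aronszajn, {\em A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J.\ Math.\ Pures Appl.\ 36 (1957), 235--249.
\bibitem{Calabi} E.\ Calabi, {\em Problems in differential geometry}, Proceedings of the United States--Japan Seminar in Differential Geometry (Kyoto, 1965), Nippon Hyoronsha, Tokyo, 1966, p.\ 170.
\bibitem{DF} B.\ Drinovec Drnov\v sek and F.\ Forstneri\v c, {\em Strongly pseudoconvex domains as subvarieties of complex manifolds}, Amer.\ J.\ Math.\ 132 (2010), 331--360.
\bibitem{FP} S.\ Fakhi and F.\ Pacard, {\em Existence result for minimal hypersurfaces with a non-zero finite number of planar ends}, Manuscripta Math.\ 103 (2000), 465--512.
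\bibitem{FMM} L.\ Ferrer, F.\ Mart\'\i n and W.\ H.\ Meeks III, {\em Existence of proper minimal surfaces of arbitrary topological type}, Adv.\ Math.\ 231 (2012), 378--413.
\bibitem{F1} F.\ Forstneri\v c, {\em The Calabi--Yau property of superminimal surfaces in self-dual Einstein four-manifolds}, J.\ Geom.\ Anal.\ 31 (2021), 4754--4780.
\bibitem{F2} F.\ Forstneri\v c, {\em The Calabi--Yau problem for minimal surfaces with Cantor ends}, Rev.\ Mat.\ Iberoam.\ 39 (2023), 2067--2077.
\bibitem{Glob} J.\ Globevnik, {\em A complete complex hypersurface in the ball of $\mathbb C^N$}, Ann.\ of Math.\ 182 (2015), 1067--1091.
\bibitem{Jones} P.\ W.\ Jones, {\em A complete bounded complex submanifold of $\mathbb C^3$}, Proc.\ Amer.\ Math.\ Soc.\ 76 (1979), 305--306.
\bibitem{JX} L.\ P.\ Jorge and F.\ Xavier, {\em A complete minimal surface in $\R^3$ between two parallel planes}, Ann.\ of Math.\ 112 (1980), 203--206.
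\bibitem{Kap} N.\ Kapouleas, {\em Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J.\ Differential Geom.\ 106 (2017), 393--449.
\bibitem{MM} F.\ Mart\'\i n and S.\ Morales, {\em Complete proper minimal surfaces in convex bodies of $\R^3$}, Duke Math.\ J.\ 128 (2005), 559--593.
\bibitem{Nad} N.\ Nadirashvili, {\em Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent.\ Math.\ 126 (1996), 457--465.
\end{thebibliography}
\end{document}
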